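\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\numberwithin{equation}{subsubsection}
\newtheorem{introthm}[subsection]{Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\brQ}{\breve{\mathbb{Q}}_p}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\rmE}{\mathrm{E}}
\newcommand{\rmF}{\mathrm{F}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\scrG}{\mathscr{G}}
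\newcommand{\scrA}{\mathscr{A}}
\newcommand{\fkM}{\mathfrak{M}}
\newcommand{\fkN}{\mathfrak{N}}
\newcommand{\BdR}{B_{\mathrm{dR}}^+}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Conj}{\mathrm{Conj}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\per}{\mathrm{per}}

\begin{document}

\title[Frobenius conjugacy classes and Gauss points]{Frobenius conjugacy classes of abelian varieties and Gauss points of period domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kisin and Zhou showed that the Frobenius of an abelian variety over a number field, at a place of good reduction, defines a conjugacy class in the Mumford--Tate group which is rational and independent of $\ell$. We give a short proof, valid in every residue characteristic, which needs no integral model of the Shimura variety attached to this group. The main step is to show that if two points of a line lie in the image of the Grothendieck--Messing period morphism, then so does the Berkovich path between them.
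\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider an abelian variety $A$ over a number field $\rmE\subset\C$, with good reduction at a place $v|p$. Put $V=\rmH^1_B(A(\C),\Q)$, and let $\rho_\ell$ be the representation of $\Gal(\overline\rmE/\rmE)$ on $V_{\Q_\ell}=\rmH^1_\et(A_{\overline\rmE},\Q_\ell)$. By a theorem of Weil, a geometric Frobenius element $\Frob_v$ has the same rational characteristic polynomial in all the $\rho_\ell$ with $\ell\ne p$. This paper is about the stronger statement in which $\GL(V)$ is replaced by the Mumford--Tate group $\bfG$ of $A$.

The group $\bfG$ is connected and reductive, and is the pointwise stabilizer of finitely many Hodge classes $s_\alpha$ in the spaces $V^{\otimes m}\otimes V^{\vee\otimes m}$. By Deligne's theorem \cite[2.9, 2.11]{De82}, the Galois group acts through a finite quotient on the $\Q$-vector space of Hodge classes in each of these spaces, compatibly with every $\rho_\ell$. So if $\rho_\ell$ takes values in $\bfG(\Q_\ell)$ for one prime $\ell$, it does so for all primes, and this can be arranged by a finite extension of $\rmE$. We assume it from now on. Let $\Conj_\bfG=\mathrm{Spec}\,\Q[\bfG]^\bfG$ be the quotient of $\bfG$ by conjugation. For $\ell\neq p$, let $\gamma_\ell\in\Conj_\bfG(\Q_\ell)$ be the image of $\rho_\ell(\Frob_v)$.

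\begin{introthm}[Kisin--Zhou]\label{main}
There is a point $\gamma\in\Conj_\bfG(\Q)$ whose image in $\Conj_\bfG(\Q_\ell)$ is $\gamma_\ell$ for every prime $\ell\neq p$.
\end{introthm}

This is a case of a conjecture of Serre \cite[12.6]{Serre}. After partial results of Noot \cite{Noot} and Kisin \cite{Ki17}, it was proved for $p>2$ in \cite{KZ}. That proof uses parahoric integral models of Shimura varieties, their local models, canonical lifts of $\mu$-ordinary points, and L.~Lafforgue's theorem on companions.

A second proof, for all $p$, is given in \cite{KZ2}. It shows that isogeny classes on suitable integral models contain reductions of special points; see also \cite{ShW}. It rests on the shtukas constructed on these models by Pappas--Rapoport \cite{PR}, and on the work of Gleason--Lim--Xu \cite{GLX} on connected components of affine Deligne--Lusztig varieties. The latter depends on the connectedness of $p$-adic period domains, which Gleason--Louren\c{c}o \cite{GL} prove by dimension estimates on stacks of bundles over the Fargues--Fontaine curve. The theorem also follows from Milne's rationality conjecture \cite[1.13]{Milne}, but the recent proof of that conjecture \cite{OAI} takes the lifting theorem of \cite{KZ2} as an input.

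Our aim is to give a direct proof which uses none of these results. The Shimura variety of $\bfG$ enters only as a complex algebraic variety. Apart from classical deformation theory, we rely on the theorems of Deligne and Blasius on Hodge classes, and on standard properties of the period morphism for $p$-divisible groups \emph{without additional structure}, which are listed in \S\ref{facts}.

To describe the argument, fix a field isomorphism $\C\cong\Cp$ inducing $v$ on $\rmE$. Let $A_0$ be the reduction of $A$ and let $D$ be its isocrystal. Then $V_\C=D_{\Cp}$, so the $\bfG(\C)$-orbit $\calF$ of the Hodge filtration is a subvariety of a Grassmannian $\Gr$ of $D_{\Cp}$. Our goal is to lift the Frobenius endomorphism $\pi$ of $A_0$ to characteristic zero, up to isogeny, in such a way that the $s_\alpha$ remain Hodge classes. The action of the lift on Betti cohomology will then give $\gamma$. We obtain the lift from the following result, whose precise form is Theorem \ref{lifting}.

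\begin{introthm}\label{intro lifting}
Let $y\in\calF$ be weakly admissible. There is a member $B$ of the Shimura family through $A$, and a quasi-isogeny over $\overline{\mathbb F}_p$ from $A_0$ to the reduction of $B$, which respects the tensors $s_\alpha$ and identifies the Hodge filtration of $B$ with $y$.
\end{introthm}

The endomorphism $\pi$ lifts to $B$, up to isogeny, as soon as it preserves $y$. A convexity argument produces such a $y$ after we replace $V$ by $V\otimes_\Q\rmF$, for a suitable totally real field $\rmF$, and enlarge $\bfG$ accordingly.

To prove Theorem \ref{intro lifting} we use the period morphism $\per:\calM\to\Gr^\an$ on the generic fiber of the Rapoport--Zink space of $A_0[p^\infty]$. Points of its image are called \emph{admissible}. A comparison of dimensions shows that the Shimura family sweeps out a whole connected component of $\per^{-1}(\calF)$. It remains to see that this component has a point above $y$. For this we join $y$ to the Hodge filtration of $A$ by an affine line in $\calF$. The Berkovich path between two classical points of a line consists of Gauss points of discs around its two ends, so the key statement is the following.

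\begin{introthm}\label{intro Gauss}
Let $f:\bbA^1_{\Cp}\to\Gr$ be a morphism such that $f(0)$ is admissible. For $0<r\le1$, the image under $f$ of the Gauss point of the disc $|u|\le r$ is admissible.
\end{introthm}

If the Gauss point were not admissible, the associated vector bundle on the Fargues--Fontaine curve would have a canonical destabilizing subbundle. Being canonical, it is invariant under the Galois group of the Gauss point, and this forces its fiber at $\infty$ to be defined over $\Cp$. The same subbundle then destabilizes at $0$.

Several of these ideas have precedents. The passage to a totally real field is taken from \cite[\S6]{KZ}. Choosing a filtration by means of a maximal torus containing Frobenius is the usual way of constructing CM lifts, as in \cite{Ki17}. That connectedness of period domains controls isogeny classes is an insight of \cite{GL,GLX}, and a version of Theorem \ref{intro lifting} is deduced from \cite{KZ2,PR,GLX} in \cite[\S3]{OAI}. The fiber product in \S\ref{fiber product} is a generic fiber version of a construction of Howard--Pappas \cite{HP}. The Galois invariance of the Harder--Narasimhan filtration is used as in the proof that weakly admissible implies admissible in \cite[Ch.~10]{FF}. Proposition \ref{invariants} is a computation in the manner of Tate \cite{Tate}, and has a counterpart for discretely valued fields with imperfect residue field in Brinon's work \cite{Brinon}. What we add is the use of Gauss points to prove connectedness, and the observation that Theorem \ref{main} can then be reached on generic fibers.

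The paper is arranged as follows. In \S2 we construct weakly admissible filtrations preserved by Frobenius. In \S3 we prove Theorem \ref{intro Gauss}, and in \S4 we deduce Theorem \ref{intro lifting}. These results are combined in \S5 to prove Theorem \ref{main}.

\smallskip
\noindent\textit{Conventions:} The prime $p$ is arbitrary. We write $k$ for the residue field of $\Cp$, and $\brQ=W(k)[1/p]\subset\Cp$. Finite extensions of $\Q_p$ and $\brQ$ are taken inside $\Cp$, and $v_p(p)=1$. We identify varieties over $\C$ and over $\Cp$ by the isomorphism fixed above. Analytic spaces are Berkovich spaces over $\Cp$.

\section{Group theoretic preliminaries}

In this section we construct the filtration along which Frobenius will be lifted in \S5. Only linear algebra and the Bruhat decomposition are involved.

\subsection{Isocrystals with tensors}

\subsubsection{}
Let $(D,\varphi)$ be an isocrystal over $\brQ$, and write $t_N(D)$ for the sum of its slopes, counted with multiplicity. Our filtrations have jumps only in degrees $0$ and $1$, so we identify a filtration with the subspace $x=\mathrm{Fil}^1\subset D_{\Cp}$. We call $x$ \emph{weakly admissible} if it is defined over a finite extension of $\brQ$ and
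$$\dim(x\cap N_{\Cp})\le t_N(N)$$
for every subisocrystal $N\subset D$, with equality for $N=D$. For an isocrystal over a finite field, we apply this definition after extending scalars to $\brQ$.

\subsubsection{}\label{isocrystal setup}
Let $q=p^a$ and $K_0=W(\Fq)[1/p]$. For the rest of \S2 we fix the following data.
\begin{itemize}
\item An isocrystal $(D,\varphi)$ over $K_0$ for which the linear map $\pi=\varphi^a$ is semisimple.
\item A connected reductive $K_0$-group $G\subset\GL(D)$ which is the pointwise stabilizer of a set of $\varphi$-invariant tensors.
\item A conjugacy class $\{\mu\}$ of cocharacters of $G_{\Cp}$ with weights $0$ and $1$ on $D_{\Cp}=D\otimes_{K_0}\Cp$.
\end{itemize}
For $\mu\in\{\mu\}$, let $x_\mu\subset D_{\Cp}$ be the subspace of weight $1$. These subspaces form a flag variety $\calF$ of $G_{\Cp}$. We assume that some $x\in\calF$ is weakly admissible.

\begin{lemma}
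There is a torus $T$ over $\Q_p$, and an identification of $T_{K_0}$ with a maximal torus of $G$, such that the action of $T$ on the $\Q_p$-vector space $D$ commutes with $\varphi$, and $\pi\in T(\Q_p)$.
\end{lemma}

\begin{proof}
The element $\pi$ fixes the tensors, so it lies in $G(K_0)$. Conjugation by $\varphi$ is a semilinear automorphism of the centralizer of $\pi$ in $G$, and its $a$-th power is the identity. The centralizer therefore descends to a $\Q_p$-group $I$ which commutes with $\varphi$, and $\pi\in I(\Q_p)$. Let $T$ be a maximal torus of $I$. Since $\pi$ is semisimple, it lies in a maximal torus of $G$, so $T_{K_0}$ is maximal in $G$. Hence $T_{K_0}$ is its own centralizer in $G$, and contains $\pi$.
\end{proof}

\subsubsection{}
Let $F_0/\Q_p$ be a finite Galois extension splitting $T$, with Galois group $\Gamma$. Decompose
$$D\otimes_{\Q_p}F_0=\bigoplus_{\chi\in X^*(T)}D[\chi]$$
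under $T_{F_0}$. Each $D[\chi]$ is $\varphi$-stable. As Frobenius permutes the factors of $K_0\otimes_{\Q_p}F_0$ transitively, $D[\chi]$ is free over this ring. Its rank $m_\chi$ is the multiplicity of $\chi$ in $D_{\Cp}$, and depends only on the $\Gamma$-orbit of $\chi$. Thus
$$(\lambda,\lambda')=\sum_\chi m_\chi\langle\chi,\lambda\rangle\langle\chi,\lambda'\rangle$$
is a $\Gamma$-invariant positive definite form on $X_*(T)_\Q$.

Define $\nu\in X_*(T)_\Q^\Gamma$ by $\langle\chi,\nu\rangle=v_p(\chi(\pi))/a$. Let $\Sigma$ be the finite non-empty set $X_*(T)\cap\{\mu\}$. For $\mu\in\Sigma$ put $\overline\mu=|\Gamma|^{-1}\sum_{\tau\in\Gamma}\tau\mu$. The next lemma is a form of Mazur's inequality.

\begin{lemma}\label{convex}
There are $\mu_1,\dots,\mu_m\in\Sigma$, not necessarily distinct, such that $\nu=\frac1m\sum_j\overline\mu_j$.
\end{lemma}

\begin{proof}
If not, $\nu$ lies outside the convex hull of the $\overline\mu$ in $X_*(T)^\Gamma_\Q$. There is then a cocharacter $\lambda\in X_*(T)^\Gamma$ with
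$$(\lambda,\mu-\nu)=(\lambda,\overline\mu-\nu)>0\qquad\text{for all }\mu\in\Sigma.$$
Let $D^i\subset D$ be the sum of the subspaces on which $\lambda$ has weight at least $i$. These are subisocrystals, and their common stabilizer is a parabolic subgroup $P\subset G$ containing $T_{K_0}$. By the Bruhat decomposition, $x\in P(\Cp)x_\mu$ for some $\mu\in\Sigma$. Since $t_N(D^i)=v_p(\det\pi|_{D^i})/a$, we get
$$e_i:=\sum_{\langle\chi,\lambda\rangle\ge i}m_\chi\langle\chi,\mu-\nu\rangle=\dim(x\cap D^i_{\Cp})-t_N(D^i).$$
By weak admissibility $e_i\le0$ for all $i$, and $e_i=0$ for $|i|$ large. Summation by parts gives $(\lambda,\mu-\nu)=\sum_ii(e_i-e_{i+1})=\sum_ie_i\le0$, a contradiction.
\end{proof}

\subsection{Filtrations preserved by Frobenius}

\subsubsection{}
For a finite extension $F/\Q_p$, we regard $D\otimes_{\Q_p}F$ as an isocrystal over $K_0$ with Frobenius $\varphi\otimes1$. Its extension of scalars to $\Cp$ is $\bigoplus_\tau D_{\Cp}$, where $\tau$ runs over the $\Q_p$-embeddings $F\to\Cp$.

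\begin{prop}\label{stable filtration}
There is a finite extension $F/\Q_p$, and $\pi$-stable subspaces $y_\tau\in\calF$, such that $y=\bigoplus_\tau y_\tau$ is a weakly admissible filtration of $D\otimes_{\Q_p}F$.
\end{prop}

\begin{proof}
Take $\mu_1,\dots,\mu_m$ as in Lemma \ref{convex}. Let $F$ be any extension of $F_0$ of degree $m$, and put $d=[F:\Q_p]$. Each element of $\Gamma$ extends to exactly $m$ embeddings $\tau$ of $F$. To these we assign cocharacters $\mu_\tau$ running through $\mu_1,\dots,\mu_m$. Then $\sum_\tau\tau^{-1}\mu_\tau=d\nu$. Put $y_\tau=x_{\mu_\tau}$. It is a sum of weight spaces of $T$, and so is stable under $\pi$.

The isocrystal $D\otimes_{\Q_p}F$ is the direct sum of the $D_\chi=D[\chi]\otimes_{F_0}F$. As $\varphi^a$ acts on $D_\chi$ by $\chi(\pi)\in F^\times$, all slopes of $D_\chi$ equal $\langle\chi,\nu\rangle$. The $\tau$-component of $(D_\chi)_{\Cp}$ is the weight space of $\tau\chi$ in $D_{\Cp}$. Hence $y$ is the direct sum of its intersections with the $(D_\chi)_{\Cp}$, and its intersection with $(D_\chi)_{\Cp}$ is the sum of the $\tau$-components for which $\langle\tau\chi,\mu_\tau\rangle=1$. If $D_\chi\ne0$, the number of such $\tau$ is
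$$\sum_\tau\langle\tau\chi,\mu_\tau\rangle=d\langle\chi,\nu\rangle.$$

An $F$-stable subisocrystal $N\subset D_\chi\otimes_{K_0}\brQ$ is free over $\brQ\otimes_{\Q_p}F$, say of rank $n$. Therefore
$$\dim(y\cap N_{\Cp})=nd\langle\chi,\nu\rangle=t_N(N).$$
If $D_\chi$ were not weakly admissible, the first step of its Harder--Narasimhan filtration as a filtered isocrystal would violate this equality. But that step is stable under the automorphisms given by $F^\times$. So each $D_\chi$ is weakly admissible, and so is their direct sum.
\end{proof}

\section{Periods of $p$-divisible groups}

In this section we prove Theorem \ref{intro Gauss}, and deduce the statement about connected components which is needed in \S4.

\subsection{Gauss points}

\subsubsection{}\label{Gauss setup}
Fix $0<r\le1$. The Gauss norm $|\sum a_iu^i|_r=\max|a_i|r^i$ defines a point $\eta_r$ of $\bbA^{1,\an}$, whose completed residue field $L$ is the completion of $\Cp(u)$ for this norm. Let $C$ be the completion of an algebraic closure $\overline L$, and put $\Gamma_L=\Gal(\overline L/L)$.

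The group $\Gamma_L$ acts on Fontaine's ring $\BdR=\BdR(C)$, a discrete valuation ring with residue map $\theta:\BdR\to C$. Fix a compatible system $\epsilon=(\epsilon_n)$ of primitive $p^n$-th roots of unity in $\Cp$. The uniformizer $t=\log[\epsilon]$ is fixed by $\Gamma_L$.

\begin{lemma}\label{constants}
The derivation $\partial=u\,d/du$ extends continuously to $L$, and its kernel on $L$ is $\Cp$.
\end{lemma}

\begin{proof}
A non-zero $f\in\Cp(u)$ has no zeros or poles on some annulus $r'<|u|<r$. In its Laurent expansion $\sum a_i(f)u^i$ on this annulus, one term dominates at all radii. Letting the radius tend to $r$ gives $|f|_r=\sup_i|a_i(f)|r^i$. So the linear forms $a_i$ extend continuously to $L$, and the same formula holds there. Both claims now follow from $a_i(\partial f)=ia_i(f)$.
\end{proof}

\begin{prop}\label{invariants}
If $b\in\BdR$ is fixed by $\Gamma_L$, then $\theta(b)\in\Cp$.
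\end{prop}

\begin{proof}
Choose a compatible system of roots $u^\flat=(u^{1/p^n})$ in $\overline L$. Let $\Gamma_\infty\subset\Gamma_L$ be its stabilizer, a normal subgroup, and let $L_\infty\subset C$ be the closure of $\bigcup_n\Cp(u^{1/p^n})$.

The Gauss norm of radius $r^{1/p^n}$ on $\Cp(u^{1/p^n})$ extends $|\cdot|_r$ and is invariant under the Galois group over $\Cp(u)$, so it is the only extension. It follows that the $u^j$, for $j\in\Z[1/p]\cap[0,1)$, form an orthogonal topological basis of $L_\infty$ over $L$. In particular there is $\sigma\in\Gamma_L$ with $\sigma(u^\flat)=\epsilon u^\flat$. Taking the coefficient of $u^0$ defines an $L$-linear map $R:L_\infty\to L$ of norm $1$ with $R\circ\sigma=R$.

For a finite sum $P=\sum a_ju^j$ with $a_j\in\Cp$ and $j\in\Z[1/p]$, the element $Q=\sum a_j^{1/p}u^{j/p}$ satisfies $|P-Q^p|\le|pP|$. Quotients of such sums are dense, so every element of $L_\infty^\times$ is a $p$-th power times an element of $1+p\calO_{L_\infty}$. Thus $L_\infty$ is perfectoid, and $\theta:W(\calO_{L_\infty}^\flat)\to\calO_{L_\infty}$ is surjective with principal kernel $(\xi)$. Since $C^{\Gamma_\infty}=L_\infty$ by the Ax--Sen--Tate theorem \cite{Ax}, we obtain an exact sequence
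$$0\to tL_\infty\to(\BdR/t^2)^{\Gamma_\infty}\xrightarrow{\ \theta\ }L_\infty\to0.$$

For $f\in L$, choose a lift $\tilde f$ in the middle term and put
$$\delta(f)=R\big((\sigma\tilde f-\tilde f)/t\big)\in L.$$
This is independent of the lift because $R\circ\sigma=R$. It is a derivation because $R$ is $L$-linear and
$$\sigma(\tilde f_1\tilde f_2)-\tilde f_1\tilde f_2=\sigma(\tilde f_1)(\sigma\tilde f_2-\tilde f_2)+\tilde f_2(\sigma\tilde f_1-\tilde f_1).$$
If $|f|\le1$ we can take $\tilde f$ to come from $W(\calO_{L_\infty}^\flat)$, which gives $|\delta(f)|\le|\theta(\xi/t)|$. So $\delta$ is continuous. It vanishes on $\Cp$, whose elements have $\Gamma_L$-invariant lifts in $\BdR(\Cp)$. Finally $\delta(u)=u$, since $\sigma[u^\flat]\equiv(1+t)[u^\flat]$ modulo $t^2$. We conclude that $\delta=\partial$.

Now let $b$ be fixed by $\Gamma_L$. Then $f=\theta(b)$ lies in $C^{\Gamma_L}=L$. Using $b$ as its lift, we find $\partial f=0$. Hence $f\in\Cp$ by Lemma \ref{constants}.
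\end{proof}

\subsection{The period morphism}

\subsubsection{}\label{RZ setup}
Let $\scrG_0$ be a $p$-divisible group of dimension $g$ over $k$, and let $D$ be its contravariant rational Dieudonn\'e module. Let $\Gr$ be the Grassmannian of $g$-dimensional subspaces of $D_{\Cp}$.

The Rapoport--Zink space $\fkM$ is a formal scheme, locally formally of finite type over $W(k)$ \cite[Theorem 2.16]{RZ}. For a $W(k)$-algebra $R$ in which $p$ is nilpotent, its $R$-points are pairs $(\scrG,\rho)$, where $\scrG$ is a $p$-divisible group over $R$ and $\rho:\scrG_{0,R/p}\to\scrG_{R/p}$ is a quasi-isogeny. Let $\calM$ be the generic fiber of $\fkM$, base changed to $\Cp$.

\subsubsection{}\label{facts}
We use the following facts. For the formulation of the first two in terms of Berkovich spaces, see \cite[\S6]{dJ} and \cite{Hartl}.

\begin{enumerate}
\item[(P1)] \cite[5.15--5.17]{RZ}. Over $\calM$, the map $\rho^*$ identifies the vector bundle with connection given by the Dieudonn\'e crystal of the universal $p$-divisible group with the constant one $D\otimes\calO_\calM$. The Hodge filtration defines a morphism $\per:\calM\to\Gr^\an$. It is defined over $\brQ$ and is \'etale, hence open.

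\smallskip
\item[(P2)] (Grothendieck--Messing theory; \cite[5.32--5.39]{RZ}.) Let $K$ be $\Cp$ or a finite extension of $\brQ$. If two points $z_i=(\scrG_i,\rho_i)\in\fkM(\calO_K)$ have the same period, then $\rho_2\rho_1^{-1}$ lifts to a quasi-isogeny $\scrG_1\to\scrG_2$. The two points are then related by a Hecke correspondence: there are morphisms $q_1,q_2:\calM'\to\calM$, with $q_1$ finite \'etale and $\per\circ q_1=\per\circ q_2$, and a point $z'\in\calM'(\Cp)$ with $q_i(z')=z_i$. Here $\calM'$ classifies subgroups of a suitable order in the generic fiber of the universal $p$-divisible group, and $q_2$ divides by the subgroup and rescales $\rho$ by a power of $p$.
\end{enumerate}

\smallskip
Call a point of $\Gr^\an$ \emph{admissible} if it is in the image of $\per$. A point with values in a complete extension of $\Cp$ is called admissible if its underlying point is.

Let $C/\Cp$ be complete and algebraically closed. Let $X_C$ be the Fargues--Fontaine curve, and $\infty\in X_C$ the distinguished point, with completed local ring $\BdR(C)$. Vector bundles on $X_C$ have Harder--Narasimhan filtrations, and a bundle of degree $0$ is semistable if and only if it is trivial \cite[Th\'eor\`eme 8.2.10]{FF}. The group $\scrG_0$ gives rise to a bundle $\calE$ of degree $g$ on $X_C$, whose completed stalk at $\infty$ is $D^\vee\otimes_{\brQ}\BdR(C)$. These constructions are functorial in $C$. For $x\in\Gr(C)$, let $\calE_x\subset\calE$ be the sheaf of sections whose value at $\infty$, an element of $D^\vee_C$, annihilates $x$. It is a bundle of degree $0$.

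\smallskip
\begin{enumerate}
\item[(P3)] (Faltings; \cite[Theorem C]{SW}.) A point $x\in\Gr(C)$ is admissible if and only if $\calE_x$ is trivial.

\smallskip
\item[(P4)] (\cite{CF} and \cite[Corollary 2.2.6]{Ki06}; see \cite[\S1]{SW}.) A point of $\Gr$ defined over a finite extension of $\brQ$ is admissible if and only if it is weakly admissible.
\end{enumerate}

\begin{thm}\label{Gauss}
Let $f:\bbA^1_{\Cp}\to\Gr$ be a morphism with $f(0)$ admissible. Then $f(\eta_r)$ is admissible for all $0<r\le1$.
\end{thm}

\begin{proof}
Take $L$ and $C$ as in \S\ref{Gauss setup}. If $\calE'\subset\calE$ is a saturated subbundle with fiber $N\subset D_C^\vee$ at $\infty$, then for every $x\in\Gr(C)$
\begin{equation}\label{degree}
\deg(\calE'\cap\calE_x)=\deg\calE'-\mathrm{rank}(N\to x^\vee).
\end{equation}

The point $f(\eta_r)$ underlies $f(u)\in\Gr(L)\subset\Gr(C)$. Suppose it is not admissible. By (P3), the first step of the Harder--Narasimhan filtration of $\calE_{f(u)}$ has positive degree. Write this step as $\calE'\cap\calE_{f(u)}$, where $\calE'$ is its saturation in $\calE$. The group $\Gamma_L$ acts on $(X_C,\infty,\calE)$ and preserves $\calE_{f(u)}$. By uniqueness of the Harder--Narasimhan filtration, it preserves $\calE'$.

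The completed stalk of $\calE'$ at $\infty$ is therefore a $\Gamma_L$-stable direct summand of $D^\vee\otimes\BdR$. Choose a $\brQ$-basis of $D^\vee$. As $\BdR$ is local, the summand is the graph of a unique matrix with respect to some partition of this basis into two subsets. The entries of this matrix are fixed by $\Gamma_L$. By Proposition \ref{invariants}, the fiber $N$ of $\calE'$ at $\infty$ is defined over $\Cp$.

The maps $N\to f(c)^\vee$, for $c\in C$, are thus the specializations of a single matrix over $\Cp[u]$. Its rank at the transcendental element $c=u$ is its generic rank, which is at least its rank at $c=0$. Regarding $f(0)$ as a point of $\Gr(C)$, we deduce from \eqref{degree} that
$$\deg(\calE'\cap\calE_{f(0)})\ge\deg(\calE'\cap\calE_{f(u)})>0.$$
This is impossible, since $\calE_{f(0)}$ is trivial by (P3).
\end{proof}

\subsection{Connected components}

\subsubsection{}
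Let $\calF\subset\Gr$ be a closed orbit of a connected reductive subgroup of $\GL(D_{\Cp})$, and put $\calM_\calF=\per^{-1}(\calF^\an)$. This is a closed analytic subspace of $\calM$. By (P1) it is smooth of pure dimension $\dim\calF$.

\begin{prop}\label{components}
Let $z\in\calM_\calF(\Cp)$, and let $y\in\calF(\Cp)$ be admissible. Then the connected component of $z$ in $\calM_\calF$ contains a $\Cp$-point with period $y$.
\end{prop}

\begin{proof}
The open Bruhat cell of $\calF$ is an affine space, and a general translate of it contains both $\per(z)$ and $y$. So there is a morphism $f:\bbA^1_{\Cp}\to\calF$ with $f(0)=\per(z)$ and $f(1)=y$. The space
$$Z=\bbA^{1,\an}\times_{\Gr^\an}\calM$$
is \'etale over the line and maps to $\calM_\calF$. Let $U\subset\bbA^{1,\an}$ be its image. Apart from its endpoints, the path from $0$ to $1$ in $\bbA^{1,\an}$ consists of the Gauss points of the discs $|u|\le r$ and $|u-1|\le r$, for $0<r\le1$. Applying Theorem \ref{Gauss} to $f(u)$ and to $f(u+1)$, we see that this path lies in $U$.

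The images of the connected components of $Z$ are open and cover $U$. We claim that any two of them are equal or disjoint. If the images of $Z_1$ and $Z_2$ meet, they share a $\Cp$-point, and this lifts to points $z_i\in Z_i(\Cp)$. Pulling back the correspondence of (P2), we get morphisms $q_1,q_2:Z'\to Z$ over the line, with $q_1$ finite \'etale, and a point $z'$ with $q_i(z')=z_i$. The connected component of $z'$ maps onto $Z_1$ under $q_1$, and into $Z_2$ under $q_2$. So the image of $Z_1$ is contained in that of $Z_2$, and the claim follows by symmetry.

The image of the connected component of $(0,z)$ is therefore open and closed in $U$. It contains $0$, hence the whole path, hence $1$. A point of this component above $1$ is a $\Cp$-point, and its image in $\calM_\calF$ is as required.
\end{proof}

\section{Shimura varieties and liftings up to isogeny}

In this section we compare $\calM_\calF$ with a Shimura variety and prove Theorem \ref{intro lifting}. We allow groups larger than the Mumford--Tate group, as this is needed in \S5.

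\subsection{The Shimura family}

\subsubsection{}\label{Shimura setup}
Let $K/\brQ$ be finite. In \S4, $A$ denotes an abelian scheme of relative dimension $g$ over $\calO_K$, with a polarization $\lambda$. Let $A_0$ be its special fiber, $D=\rmH^1_\cris(A_0/W(k))[1/p]$, and $V=\rmH^1_B(A(\C),\Q)$. The Betti comparison isomorphisms, smooth proper base change and the Berthelot--Ogus isomorphism give identifications
\begin{equation}\label{identifications}
V_{\Q_\ell}=\rmH^1_\et(A_0,\Q_\ell)\quad(\ell\ne p),\qquad V_\C=\rmH^1_\dR(A_{\Cp})=D_{\Cp}.
\end{equation}

Let $h$ be the Hodge structure on $V$, and $\psi$ the alternating form given by $\lambda$. Let $\bfH\subset\GSp(V,\psi)$ be a connected reductive $\Q$-subgroup such that $h$ factors through $\bfH_\R$, and such that $(\bfH,X)$ is a Shimura datum, where $X$ is the $\bfH(\R)$-conjugacy class of $h$. Choose finitely many tensors $s_\alpha$ on $V$ with pointwise stabilizer $\bfH$.

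We apply \S3 with $\scrG_0=A_0[p^\infty]$, and with $\calF\subset\Gr$ the $\bfH(\C)$-orbit of the Hodge filtration of $A$. Let $z_0\in\fkM(\calO_K)$ be the point given by $A[p^\infty]$ and the unique quasi-isogeny over $\calO_K/p$ lifting the identity of $\scrG_0$. Its period is the Hodge filtration of $A$.

\subsubsection{}\label{family}
Fix $n\ge3$ prime to $p$, and a level $n$ structure on $A$. Let $\scrA$ be Mumford's moduli scheme over $W(k)$ of $g$-dimensional abelian schemes with a polarization of degree $\deg\lambda$ and a level $n$ structure.

Let $X^+\subset X$ be the connected component of $h$. Taking Hodge filtrations identifies it with an open subset of $\calF(\C)$. Let $\Delta\subset\bfH(\Q)$ be the group of elements which preserve $X^+$ and $\rmH^1_B(A(\C),\Z)$, and act trivially on the latter modulo $n$. Then $S=\Delta\backslash X^+$ is a connected component of a Shimura variety for $(\bfH,X)$. It is a smooth complex algebraic variety of dimension $\dim\calF$, and the natural map $S\to\scrA_\C$ is a finite morphism \cite[\S1, especially Proposition 1.15]{De71}. We write $B_s$ for the abelian variety attached to $s\in S(\C)$. The image $s_0$ of $h$ has $B_{s_0}=A_\C$.

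The $s_\alpha$ are $\Delta$-invariant, so they define global sections of tensor constructions on the relative Betti cohomology of this family. These give sections in $\ell$-adic cohomology, and horizontal sections in de Rham cohomology. The latter are algebraic because the Gauss--Manin connection has regular singularities \cite[II]{De70}. In each theory we denote the value at $s$ by $s_{\alpha,s}$. A lift of $s$ to $X^+$ determines an isomorphism
$$\beta:V\xrightarrow{\ \sim\ }\rmH^1_B(B_s(\C),\Q)$$
which takes $s_\alpha$ to $s_{\alpha,s}$, and under which the Hodge filtration of $B_s$ corresponds to a point of $\calF$.

\subsubsection{}\label{fiber product}
We recall the map from the Rapoport--Zink space to $\scrA$, cf.\ \cite[Ch.~6]{RZ}. Let $(\scrG,\rho)\in\fkM(R)$. By the Serre--Tate theorem \cite[1.2.1]{Katz}, there is a unique abelian scheme $B$ over $R$ with $B[p^\infty]=\scrG$, together with a $p$-power quasi-isogeny $A_{0,R/p}\to B_{R/p}$ inducing $\rho$. We denote this quasi-isogeny by $\rho$ as well. It identifies the prime-to-$p$ torsion of $B$ with that of $A_0$.

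Let $\fkN\subset\fkM$ be the locus where $\rho$ has height $0$ and the quasi-isogeny $\scrG\to\scrG^\vee$ induced by $\lambda$ is an isogeny. This is a closed formal subscheme \cite[Proposition 2.9]{RZ}, and it contains $z_0$. Over $\fkN$, the abelian scheme $B$ inherits a polarization of degree $\deg\lambda$ and a level structure, so we get a morphism $\fkN\to\scrA$. By the Serre--Tate theorem and the rigidity of quasi-isogenies, it induces isomorphisms on completed local rings at $k$-points.

Let $\calN\subset\calM$ be the generic fiber of $\fkN$ over $\Cp$. The map $\calN\to\scrA_{\Cp}^\an$ is then an open immersion on the tube of each $k$-point of $\fkN$, and so is a local isomorphism at every $\Cp$-point. Let $Y$ be the connected component of $(z_0,s_0)$ in
$$\calN\times_{\scrA^\an_{\Cp}}S^\an_{\Cp}.$$
The projection to $S^\an_{\Cp}$ shows that $Y$ is smooth of dimension $\dim\calF$. The projection $Y\to\calM$ is finite, since $S\to\scrA_\C$ is finite and $\calN$ is closed in $\calM$.

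For $(z,s)\in Y(\Cp)$, the quasi-isogeny $\rho$ at $z$ and \eqref{identifications} give isomorphisms
$$\rho_\ell^*:\rmH^1_\et(B_s,\Q_\ell)\to V_{\Q_\ell}\quad(\ell\ne p),\qquad\rho^*_\dR:\rmH^1_\dR(B_s)\to V_\C.$$

\begin{lemma}\label{tensors}
For $(z,s)\in Y(\Cp)$ and $\beta$ as in \S\ref{family}, we have $\rho_\ell^*\circ\beta\in\bfH(\Q_\ell)$ for all $\ell\neq p$, and $\rho_\dR^*\circ\beta\in\bfH(\C)$.
\end{lemma}

\begin{proof}
We must show that $\rho_\ell^*$ and $\rho^*_\dR$ take $s_{\alpha,s}$ to $s_\alpha$. This holds at $(z_0,s_0)$. Over $Y$, the quasi-isogeny $\rho$ trivializes the $\ell^m$-torsion of the family for all $m$, and hence its $\ell$-adic cohomology. By (P1) it also trivializes the de Rham cohomology together with the Gauss--Manin connection. The tensors, pulled back from $S$, are thus sections of a constant $\ell$-adic sheaf, or horizontal sections of a trivial connection. As $Y$ is smooth and connected, they are constant.
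\end{proof}

\begin{prop}\label{image}
The image of $Y\to\calM$ is the connected component of $z_0$ in $\calM_\calF$.
\end{prop}

\begin{proof}
For $(z,s)\in Y(\Cp)$, the period of $z$ is the image of the Hodge filtration of $B_s$ under $\rho^*_\dR$. By \S\ref{family} and Lemma \ref{tensors} it lies in $\calF$. Since $Y$ is reduced and connected, it maps into the connected component of $z_0$ in $\calM_\calF$. The map is finite, so its image is a closed analytic subset of dimension $\dim Y=\dim\calF$. The component is smooth and connected of the same dimension, so its proper closed analytic subsets have smaller dimension. The proposition follows.
\end{proof}

\subsection{Liftings with prescribed Hodge filtration}

\begin{thm}\label{lifting}
In the situation of \S\ref{Shimura setup}, let $y\in\calF$ be weakly admissible. There exist a finite extension $K'/\brQ$, an abelian scheme $B$ over $\calO_{K'}$ with special fiber $B_0$, a quasi-isogeny $\rho:A_0\to B_0$, and an isomorphism $\beta:V\to\rmH^1_B(B(\C),\Q)$, with the following properties.
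\begin{enumerate}
\item The map $\rho_\dR^*$ takes the Hodge filtration of $B$ to $y$.
\item We have $\rho_\ell^*\circ\beta\in\bfH(\Q_\ell)$ for all $\ell\ne p$, and $\rho^*_\dR\circ\beta\in\bfH(\C)$.
\end{enumerate}
\end{thm}

\begin{proof}
By (P4), $y$ is admissible. By Propositions \ref{components} and \ref{image}, there is a point $(z,s)\in Y(\Cp)$ with $\per(z)=y$. Since $\per$ is \'etale and $y$ is defined over a finite extension of $\brQ$, we have $z\in\fkN(\calO_{K'})$ for some finite $K'/\brQ$. The image of $z$ in $\scrA(\calO_{K'})$ is an abelian scheme $B$ with $B_\C=B_s$, and it comes with a quasi-isogeny $\rho$. Property (1) says that $\per(z)=y$, and (2) is Lemma \ref{tensors}.
\end{proof}

\begin{cor}\label{endomorphism}
Let $\pi$ be a self-isogeny of $A_0$ whose action on $D_{\Cp}$ preserves some weakly admissible $y\in\calF$. Then there is an automorphism $\gamma_0$ of the $\Q$-vector space $V$ such that, for every $\ell\ne p$, the action of $\pi$ on $V_{\Q_\ell}$ is conjugate to $\gamma_0$ by an element of $\bfH(\Q_\ell)$. The action of $\pi$ on $D_{\Cp}=V_\C$ is conjugate to $\gamma_0$ by an element of $\bfH(\C)$.
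\end{cor}

\begin{proof}
Take $(B,\rho,\beta)$ as in the theorem. The points $(B[p^\infty],\rho)$ and $(B[p^\infty],\rho\pi)$ both have period $y$. By (P2), $\rho\pi\rho^{-1}$ lifts to a self-quasi-isogeny of $B[p^\infty]$. By the Serre--Tate theorem and Grothendieck's existence theorem, applied to a multiple, it lifts to an element $\tilde\pi\in\End(B)\otimes\Q$. Put $\gamma_0=\beta^{-1}\tilde\pi^*\beta$. In $\ell$-adic and in de Rham cohomology we have $(\rho^*\beta)\gamma_0=\pi^*(\rho^*\beta)$, so the result follows from Theorem \ref{lifting} (2).
\end{proof}

\section{Frobenius conjugacy classes}

We return to the abelian variety $A/\rmE$ of the introduction, with its Mumford--Tate group $\bfG$, and combine the results of \S2 and \S4.

\subsection{Mumford--Tate groups}

\subsubsection{}\label{crystalline}
Let $\Fq$ be the residue field at $v$, with $q=p^a$, and put $K_0=W(\Fq)[1/p]$. Let $A_0/\Fq$ be the reduction of $A$, and $D=\rmH^1_\cris(A_0/W(\Fq))[1/p]$. As in \eqref{identifications} we have $V_\C=D_{\Cp}$. We take $\Frob_v$ in the decomposition group determined by $\overline\rmE\subset\C\cong\Cp$. The Frobenius endomorphism $\pi$ of $A_0$ then acts on $V_{\Q_\ell}$ as $\rho_\ell(\Frob_v)$ for $\ell\ne p$, and on $D$ as $\varphi^a$. It acts semisimply, because it is central in the semisimple algebra $\End(A_0)\otimes\Q$.

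Let $s_\alpha$ be the Hodge classes defining $\bfG$. By the theorem of Blasius and Wintenberger \cite[Theorems 0.3 and 5.3]{Blasius}, the $p$-adic comparison isomorphism takes the $p$-adic \'etale realization of a Hodge class on $A$ to its de Rham realization. The \'etale realization of $s_\alpha$ is fixed by $\Gal(\overline\Q_p/\rmE_v)$. The crystalline comparison isomorphism $V_{\Q_p}\otimes B_\cris\cong D\otimes B_\cris$ respects the actions of Galois and Frobenius, so it takes this realization to a $\varphi$-invariant tensor on $D$. Hence $s_\alpha$, viewed as a tensor on $V_\C=D_{\Cp}$, is defined over $K_0$ and is fixed by $\varphi$.

The stabilizer $G\subset\GL(D)$ of these tensors satisfies $G_{\Cp}=\bfG_\C$. Let $\{\mu\}$ be the class of the cocharacter which has weight $1$ on $\rmH^{1,0}$ and weight $0$ on $\rmH^{0,1}$. The Hodge filtration $x$ of $A$ is weakly admissible by (P4). So we are in the situation of \S\ref{isocrystal setup}, with $\calF=\bfG(\C)x$. We fix $F/\Q_p$ and $y=\bigoplus_\tau y_\tau$ as in Proposition \ref{stable filtration}.

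\subsubsection{}\label{restriction}
Let $d=[F:\Q_p]$. There is a totally real field $\rmF$ with $\rmF\otimes_\Q\Q_p\cong F$. Indeed, by Krasner's lemma it suffices to adjoin to $\Q$ a root of a monic polynomial of degree $d$ which is $p$-adically close to a defining polynomial of $F$, and close over $\R$ to a polynomial with $d$ distinct real roots.

A $\Q$-basis of $\rmF$ identifies the Betti cohomology of $A^d$ with $V'=V\otimes_\Q\rmF$, and the isocrystal of $A_0^d$ with $D\otimes_{\Q_p}F$. Let $\psi$ be a polarization of the Hodge structure $V$. The trace form of $\rmF$ is positive definite, so $\psi'=\mathrm{Tr}_{\rmF/\Q}\circ\psi_\rmF$ is a polarization of $V'$. After scaling, it comes from a polarization of $A^d$, defined over a finite extension of $\rmE$. Put
$$\bfH=\bfG\cdot\Res_{\rmF/\Q}\bfG_\rmF^\der\subset\Res_{\rmF/\Q}\bfG_\rmF,$$
where $\bfG$ is embedded diagonally. This is a connected reductive subgroup of $\GSp(V',\psi')$, and the Hodge structure $h$ of $V'$ factors through $\bfH_\R$.

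The conjugacy class of $h$ makes $\bfH$ a Shimura datum. The axioms on the Hodge types of the Lie algebra and on the Cartan involution are inherited from $\GSp(V',\psi')$. If $h$ were trivial in a $\Q$-simple factor of $\bfH^\ad$, then $\bfG$ would map trivially to that factor, being the smallest $\Q$-subgroup through which $h$ factors. This cannot happen, because $\bfG_\C$ surjects onto each simple factor of $\bfH^\ad_\C=\prod_\tau\bfG^\ad_\C$.

The Hodge filtration of $A^d$ is $\bigoplus_\tau x$. Since $\bfG^\der(\C)$ acts transitively on $\calF$, its $\bfH(\C)$-orbit is $\prod_\tau\calF$. In particular this orbit contains $y$.

\subsection{The main theorem}

\begin{prop}\label{over F}
There is an element $\gamma_0\in\bfG(\rmF)$ which is conjugate to $\rho_\ell(\Frob_v)$ in $\bfG(\rmF\otimes_\Q\Q_\ell)$ for every $\ell\ne p$, and to $\varphi^a$ in $\bfG(\rmF\otimes_\Q\Cp)$.
\end{prop}

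\begin{proof}
Extend $A^d$ to an abelian scheme over $\calO_K$, for a sufficiently large finite extension $K/\brQ$. By \S\ref{restriction}, this abelian scheme and the group $\bfH$ are as in \S\ref{Shimura setup}. The filtration $y$ is weakly admissible, lies in the orbit of the Hodge filtration, and is preserved by the $q$-Frobenius endomorphism of $A_0^d$. Corollary \ref{endomorphism} gives an automorphism $\gamma_0$ of $V'$ which is $\bfH(\Q_\ell)$-conjugate to $\rho_\ell(\Frob_v)$ for each $\ell\neq p$, and $\bfH(\Cp)$-conjugate to $\varphi^a$.

As $\rho_\ell(\Frob_v)\in\bfG(\Q_\ell)\subset\bfH(\Q_\ell)$, the element $\gamma_0$ lies in $\bfH(\Q_\ell)$. Being rational, it lies in $\bfH(\Q)$. The proposition follows from the inclusion $\bfH\subset\Res_{\rmF/\Q}\bfG_\rmF$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f\in\Q[\bfG]^\bfG$ and $\ell\ne p$. By Proposition \ref{over F},
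$$f(\gamma_0)\otimes1=1\otimes f(\rho_\ell(\Frob_v))\qquad\text{in }\rmF\otimes_\Q\Q_\ell.$$
The subrings $\rmF\otimes1$ and $1\otimes\Q_\ell$ intersect in $\Q$. So $f(\gamma_0)$ is rational and equal to $f(\rho_\ell(\Frob_v))$. The homomorphism $f\mapsto f(\gamma_0)$ is therefore a point $\gamma\in\Conj_\bfG(\Q)$, and its image in $\Conj_\bfG(\Q_\ell)$ is $\gamma_\ell$ for every $\ell\ne p$.
\end{proof}

\subsection{Refinements}

\subsubsection{}
The argument also identifies $\gamma$ with the class of the crystalline Frobenius. This recovers the case $\ell=p$ of the compatibility proved in \cite{KZ2}, at places of good reduction.

\begin{cor}
The image of $\varphi^a\in G(K_0)\subset\bfG(\Cp)$ in $\Conj_\bfG(\Cp)$ is $\gamma$.
\end{cor}

\begin{proof}
For $f\in\Q[\bfG]^\bfG$, Proposition \ref{over F} gives $f(\gamma_0)\otimes1=1\otimes f(\varphi^a)$ in $\rmF\otimes_\Q\Cp$, and we have seen that $f(\gamma_0)\in\Q$.
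\end{proof}

\end{document}
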